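\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathpazo,microtype}
\usepackage[linesnumbered,ruled,lined]{algorithm2e}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{condition}{Condition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\AC}{\mathsf{AC}^0}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\artanh}{artanh}

\title{Low-Degree Learning beyond the Phase Transition\\ via Field Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

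\begin{document}
\maketitle

\begin{abstract}
We prove that constant-depth circuits have polynomial approximations of polylogarithmic degree under every ferromagnetic Ising model whose external fields are bounded below by a positive constant. The graph and the temperature are arbitrary. Consequently, $\AC$ is agnostically learnable in quasipolynomial time under these distributions, without knowledge of the model. More generally, any degree bound for the uniform distribution that survives fixing and identifying variables carries over to these models, with a polylogarithmic loss.

Earlier results on general graphs need high-temperature assumptions, whereas here the Glauber dynamics can be exponentially slow. We use a global chain as the noise operator: the \emph{field dynamics} on the satisfied bonds of a configuration. Its posterior is a product distribution, and we show that it damps high-degree functions exponentially in the degree, at every temperature.
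\end{abstract}

\section{Introduction}

The Ising model is the standard example of a correlated distribution on the Boolean cube. It is a natural test of which theorems about product distributions really need independence.

Let $G=(V,E)$ be a simple graph with $n=|V|$ vertices, let $J\in(0,\infty)^E$ be the couplings, and let $h\in[0,\infty)^V$ be the external fields. The \emph{ferromagnetic Ising model} is the distribution
\[
\forall\sigma\in\{\pm1\}^V,\qquad
\mu_{J,h}(\sigma)\propto\exp\Big(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_{v\in V}h_v\sigma_v\Big).
\]
Its \emph{width} is $\max_v\sum_uJ_{uv}$. Large couplings correspond to low temperature. For a distribution $\mu$ and a function $f$ on the cube, write
\[
\err_k(f;\mu):=\min_{\deg p\le k}\big(\E_\mu(f-p)^2\big)^{1/2}.
\]

A basic problem in learning theory is to decide when $\err_k(f;\mu)$ is small throughout a concept class. Whenever it is, polynomial regression learns the class under $\mu$ in time $n^{O(k)}$, even with adversarial label noise~\cite{KKMS08}.

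\subsection{Learning constant-depth circuits at every temperature}

Linial, Mansour and Nisan~\cite{LMN93} showed that polylogarithmic degree suffices for $\AC$ under the uniform distribution. Their theorem was extended to product distributions in~\cite{FJS91,BOW10} and sharpened in~\cite{Tal17}. Extending it to natural correlated distributions is a long-standing problem; Kanade and Mossel~\cite{KM15} raised it for Markov random fields with rapidly mixing dynamics.

The high-temperature case is now well understood. Chandrasekaran, Gaitonde, Moitra and Vasilyan first treated models with strong spatial mixing on graphs of polynomial growth (in the first version of~\cite{CGMV26}). Feng, Yang, Yu and Zhang~\cite{FYYZ26} treated all bounded-degree graphs under Dobrushin-type conditions. The strongest result, in the current version of~\cite{CGMV26}, covers Ising models whose interaction matrix has bounded operator norm and whose Glauber dynamics has a dimension-free Poincar\'e inequality under every pinning.

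These hypotheses fail at low temperature, and an external field does not restore them. On the complete graph with couplings $\beta/n$, $\beta>1$, and a small constant field, the minus phase is metastable and the Glauber dynamics is exponentially slow~\cite{CGOV84}. For approximate counting, Jerrum and Sinclair~\cite{JS93} showed that the phase transition of a ferromagnet is not a computational barrier. We prove the same for learning, for all ferromagnets in a field.

\begin{theorem}[constant-depth circuits]\label{thm:ac0}
Let $\delta\in(0,1]$ and $d\ge1$ be constants, and let $\epsilon\in(0,1/2]$. Let $\mu=\mu_{J,h}$ be a ferromagnetic Ising model on $n\ge2$ vertices with $h_v\ge\delta$ for all $v$. Every $f:\{\pm1\}^V\to\{\pm1\}$ computed by a circuit of depth $d$ and size $s$ satisfies $\err_k(f;\mu)\le\epsilon$ for some
\[
k=O_d\big(\log^{d-1}(2s)\big)\cdot\big(\log(2n/\epsilon)\big)^{O_\delta(1)}.
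\]
Hence such circuits can be agnostically learned under $\mu$, with excess error $O(\epsilon)$, in time $\mathrm{poly}(n^k,1/\epsilon)$. The learner is not given $G$, $J$ or $h$.
\end{theorem}

The bound does not depend on the maximum degree, the couplings, or the size of the fields. As far as we know, no earlier theorem of this type holds on all graphs at all temperatures. Braverman's argument~\cite{Bra10} turns it into a pseudorandomness statement.

\begin{corollary}[local marginals fool circuits]\label{cor:fool}
In the setting of Theorem~\ref{thm:ac0}, there is $k=(\log(2ns/\epsilon))^{O_{\delta,d}(1)}$ such that every distribution $\nu$ with the same $k$-wise marginals as $\mu$ satisfies $|\E_\nu f-\E_\mu f|\le\epsilon$.
\end{corollary}

\subsection{A transfer theorem for general concept classes}

A \emph{minor} of $f$ is a function obtained by fixing some variables to constants and identifying groups of the remaining ones. We call $f:\{\pm1\}^V\to[-1,1]$ \emph{$(r,\epsilon)$-concentrated} if every minor $f'$, including $f$ itself, satisfies $\err_r(f';\mathrm{uniform})\le\epsilon$. This is the only property of circuits that we use.

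\begin{theorem}[transfer theorem]\label{thm:transfer}
Let $\delta\in(0,1]$, $\epsilon\in(0,1/2]$, and let $r\ge1$ be an integer. Let $\mu=\mu_{J,h}$ be a ferromagnetic Ising model on $n\ge2$ vertices with $h_v\ge\delta$ for all $v$. Every $(r,\epsilon)$-concentrated $f$ satisfies $\err_k(f;\mu)\le4\epsilon$ for some
\[
k=r\cdot\big(\delta^{-1}\log(2n/\epsilon)\big)^{O(\delta^{-2})}.
\]
\end{theorem}

For example, intersections of $m$ halfspaces are $(O(\epsilon^{-4}\log(m+1)),\epsilon)$-concentrated~\cite{Kan14}, and monotone Boolean functions are $(O(\epsilon^{-2}\sqrt n),\epsilon)$-concentrated~\cite{BT96}. For constant $\epsilon$ and $\delta$, these classes are therefore agnostically learnable under $\mu$ in time $(m+1)^{\mathrm{polylog}\,n}$ and $2^{\widetilde O(\sqrt n)}$, respectively.

\begin{remark}
The proof needs the lower bound on the fields, and the zero-field model at general temperature remains open. Our results also do not subsume those of~\cite{CGMV26}, which at high temperature allow couplings and fields of both signs and, for classes such as halfspaces, give degrees independent of $n$.
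\end{remark}

\subsection{Technique overview}

Our starting point is the parallel sampler of Chen, Liu, Yin and Zhang~\cite{CLYZ25}. They avoid single-site dynamics on the spins and use the global chain of a localization scheme~\cite{CE22}: pass the sample through a noisy channel, then resample from the posterior. The channel is chosen to be strong enough that the posterior is easy, and weak enough that the chain forgets quickly. For ferromagnets in a field, they obtain both properties from the field dynamics~\cite{CFYZ21} on edge variables.

Polynomial approximation needs a similar pair of properties. Let $g$ be the residual of $f$ after projecting onto low-degree polynomials, so that $\|g\|^2=\E[fg]$. We look for a channel $\sigma\mapsto Y$ such that:
\begin{itemize}
\item $f(\sigma)$ has a nearly unbiased estimator $\Psi(Y)$ of magnitude $n^{O(r)}$;
\item $\E[g\mid Y]$ is exponentially small in the degree.
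\end{itemize}
Then $\E[fg]\approx\E\big[\Psi\cdot\E[g\mid Y]\big]$ is small.

Our channel reveals \emph{satisfied bonds}, meaning monochromatic edges and plus spins, at Poisson times. A minus spin is never revealed, so every posterior before time $1$ is again a ferromagnet in a positive field. At time $1$ the revealed edges form the Edwards--Sokal configuration~\cite{ES88}, whose clusters have independent spins. This gives the first property.

For the second, let $\Phi(t)=\E\big[\E[g\mid Y_t]^2\big]$. Orthogonality makes $\Phi$ vanish to high order at $t=0$. We show that the exponent $t\Phi'/\Phi$ decreases no faster than a posterior variance bound allows. This kind of monotonicity is due to Klartag and Putterman~\cite{KP23} for the heat flow and has a discrete counterpart in the work of Gotlib and Kaufman~\cite{GK22}. It was brought to learning in~\cite{CGMV26}, for the channel that erases spins. That channel retains the metastable phase, so we prove a version for Poisson channels and apply it to bonds.

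Away from time $1$, the variance bound comes from random currents~\cite{GHS70,Aiz82}. It is a variant of the spectral independence bound of Chen and Zhang~\cite{CZ23}; see also~\cite{CJMYZ26}, which analyzes the Swendsen--Wang chain as a field dynamics on edges. To get exponential decay at time $1$, we must run the channel slightly longer, and the posterior then becomes antiferromagnetic. Dobrushin's condition handles this short window.

These steps lose a polynomial factor in the width. To remove the dependence on the width, we cap the large couplings and freeze the vertices of large weighted degree. The freezing is implemented by an explicit polynomial in the number of such vertices with spin $-1$.

\section{Preliminaries}

\subsection{Notation}
Logarithms are natural. We write $\nu(F)=\E_\nu F$ and $\|F\|_\nu=\nu(F^2)^{1/2}$. Polynomials on the cube are multilinear. A \emph{bond} is an element of $E\cup V$. For an edge $e=uv$ we put $\sigma_e=\sigma_u\sigma_v$. A vertex $v$ is viewed as an edge from $v$ to a \emph{ghost} vertex with spin $+1$, and its coupling is the field at $v$. A bond $e$ is \emph{satisfied} if $\sigma_e=1$.

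\subsection{Correlation and Poincar\'e inequalities}

\begin{lemma}[Griffiths inequalities; see {\cite[Chapter 3]{FV17}}]\label{lem:gks}
In an Ising model with nonnegative couplings and fields, $\E\sigma_e$ is nonnegative for each bond $e$, and is nondecreasing in every coupling and field.
\end{lemma}

\begin{lemma}[\cite{Wu06}]\label{lem:dob}
Let $\nu$ have full support on $\{\pm1\}^I$. For $i\ne j$, let $c_{ij}$ be the largest change in $\nu(\sigma_i=1\mid\sigma_{-i})$ caused by flipping $\sigma_j$. If $\sum_{j\ne i}c_{ij}\le1/2$ for all $i$, then every $F$ satisfies
$\Var_\nu F\le2\sum_i\E_\nu\Var_\nu(F\mid\sigma_{-i})$.
\end{lemma}

\subsection{Field dynamics}\label{sec:field}
Let $\mu$ be a distribution on $\{\pm1\}^V$. Let $(\phi_e)_{e\in\B}$ be finitely many $\{0,1\}$-valued functions, all equal to $1$ at some common point of the support of $\mu$, and let $\rho_e>0$ be rates. Put $\phi_A=\prod_{e\in A}\phi_e$ and $H=\sum_e\rho_e\phi_e$.

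Given $\sigma\sim\mu$, run independent Poisson processes $N_e(t)$ of rates $\rho_e\phi_e(\sigma)$, and let $Y_t=\{e:N_e(t)>0\}$. Then
\begin{equation}\label{eq:channel}
\Pr[Y_t=A\mid\sigma]=\phi_A(\sigma)\,\e^{-tH(\sigma)}\prod_{e\in A}(\e^{t\rho_e}-1).
\end{equation}
The law of $\sigma$ given $Y_t=A$, or given any value of $N(t)$ with support $A$, is
\[
\nu_{t,A}(\sigma)\propto\mu(\sigma)\,\phi_A(\sigma)\,\e^{-tH(\sigma)}.
\]
This is the negative-field localization of the random set $\{e:\phi_e(\sigma)=1\}$. Drawing $Y_t$ and then resampling from $\nu_{t,Y_t}$ is one step of its field dynamics.

\subsection{Approximation on product spaces}
Under a product distribution, $f=\sum_Sf^{=S}$ is an orthogonal decomposition, where
$f^{=S}=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\E[f\mid x_{S'}]$; see~\cite[Chapter 8]{OD14}. Write $f^{\le r}=\sum_{|S|\le r}f^{=S}$. The next lemma is a form of the reduction in~\cite{BOW10}, also used in~\cite{FYYZ26}.

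\begin{lemma}\label{lem:product}
If $f$ is $(r,\epsilon)$-concentrated, then $\|f-f^{\le2r}\|_\pi^2\le2\epsilon^2$ for every product distribution $\pi$.
\end{lemma}
\begin{proof}
Let $w_j=\sum_{|S|=j}\|f^{=S}\|_\pi^2$. Draw $x,y\sim\pi$ independently. Let $f_{x,y}(z)$ be the value of $f$ at the point whose $i$th coordinate is $x_i$ if $z_i=1$ and $y_i$ otherwise. Let $\bar w_j$ be the expected level-$j$ Fourier weight of $f_{x,y}$ under the uniform distribution. Up to negated and dummy inputs, $f_{x,y}$ is a minor of $f$, so $\sum_{j>r}\bar w_j\le\epsilon^2$.

Two $\alpha$-correlated uniform strings select the same one of $x_i,y_i$ with probability $(1+\alpha)/2$. Computing noise stability therefore gives $\sum_j\bar w_j\alpha^j=\sum_jw_j(\frac{1+\alpha}2)^j$. Comparing coefficients,
\[
\epsilon^2\ge\sum_jw_j\Pr[\mathrm{Bin}(j,\tfrac12)>r]\ge\tfrac12\sum_{j>2r}w_j.\qedhere
\]
\end{proof}

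\begin{lemma}[\cite{Tal17}]\label{lem:tal}
For $\epsilon\in(0,1/2]$, a circuit $f$ of depth $d$ and size $s$ has $\err_r(f;\mathrm{uniform})\le\epsilon$ for some $r=O_d(\log^{d-1}(2s)\log(1/\epsilon))$.
\end{lemma}

\subsection{Model of learning}
Circuits have AND and OR gates of unbounded fan-in, applied to literals. An agnostic learner receives independent pairs $(\sigma,y)$, where $\sigma\sim\mu$ and the label $y\in\{\pm1\}$ has an arbitrary conditional law. Its \emph{excess error} is the misclassification probability of its output minus that of the best member of the class $\mathcal C$.

\begin{lemma}[\cite{KKMS08}]\label{lem:kkms}
If $\err_k(f;\mu)\le\epsilon$ for all $f\in\mathcal C$, then $L^1$ polynomial regression achieves excess error $O(\epsilon)$, with probability at least $0.9$, in time $\mathrm{poly}(n^k,1/\epsilon)$.
\end{lemma}

\section{Low-degree approximation via field dynamics on bonds}\label{sec:main}

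Consider first a model $\mu=\mu_{J,h}$ of width at most $W$, where $W\ge1$, with all fields at least $\delta\in(0,1]$. We apply Section~\ref{sec:field} with $\B=E\cup V$, with $\phi_e=(1+\sigma_e)/2$, and with the parameters of Table~\ref{tab:par}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{cll}
\hline
parameter & value & role\\
\hline
$\rho_{uv}$ & $2J_{uv}$ & rate of an edge\\
$\rho_v$ & $\delta/2$ & rate of a vertex\\
$\theta$ & $\delta/(8W)$ & half-length of the Dobrushin window\\
$\tau$ & $\tanh^2(\delta/2)$ & lower bound on the chance of a link to the ghost\\
$\gamma$ & $\e^{-17}\theta^{1+4/\tau}$ & rate of decay in the degree\\
\hline
\end{tabular}
\caption{Parameters of the bond channel}\label{tab:par}
\end{table}

The posteriors of this \emph{bond channel} are
\begin{equation}\label{eq:post}
\nu_{t,A}(\sigma)\propto\phi_A(\sigma)\exp\Big((1-t)\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_v\Big(h_v-\frac{t\delta}4\Big)\sigma_v\Big).
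\end{equation}
The couplings vanish at $t=1$. Given only the revealed edges $B=Y_1\cap E$, the law of $\sigma$ is proportional to $\phi_B(\sigma)\exp(\sum_vh_v\sigma_v)$. Thus $\sigma$ is constant on each component of $(V,B)$, and the component spins follow a product distribution $\pi_B$. Algorithm~\ref{alg:est} uses this to estimate $f(\sigma)$ from $Y_1$. It is only a device for the analysis; the learner runs polynomial regression.

\begin{algorithm}[ht]
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{A function $f$, an integer $r$, and the revealed bonds $Y_1\subseteq E\cup V$.}
\Output{An estimate $\Psi(Y_1)$ of $f(\sigma)$.}
$B\gets Y_1\cap E$; represent each component of $(V,B)$ by its first vertex\;
let $f_B$ be the minor of $f$ that identifies each variable with its representative\;
let $p_B=f_B^{\le2r}$ under $\pi_B$, and expand it as $p_B=\sum_{S\subseteq V}c_S\prod_{v\in S}\phi_v$\;
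\Return $\sum_{S\subseteq Y_1\cap V}c_S\,(1-\e^{-\delta/2})^{-|S|}$\;
\caption{Estimator for the bond channel}\label{alg:est}
\end{algorithm}

\begin{theorem}\label{thm:width}
Let $\mu$ be as above and let $\epsilon\in(0,1/2]$. Every $(r,\epsilon)$-concentrated $f$ satisfies $\err_{2\ell}(f;\mu)\le2\epsilon$, where
\[
\ell=\Big\lceil\frac2\gamma\Big(2r\log\frac{21n}\delta+\log\frac2\epsilon\Big)\Big\rceil.
\]
\end{theorem}

When $W$ and $\delta$ are constants, as on a bounded-degree graph at any fixed temperature, the degree is $O(r\log n+\log(1/\epsilon))$. The next lemma reduces every model to one of polylogarithmic width.

\begin{lemma}\label{lem:reduce}
Let $\mu,\delta,\epsilon$ be as in Theorem~\ref{thm:transfer}. Put $L=\log(2n/\epsilon)$ and $W=2L^2/\tanh(\delta/2)$. There are a set $U\subseteq V$ and a ferromagnetic Ising model $\mu''$ on $V\setminus U$, of width at most $W$ and with fields at least $\delta$, for which the following holds. Let $f:\{\pm1\}^V\to[-1,1]$, and let $f''$ be obtained by fixing the spins in $U$ to $+1$. If $k\ge1$ and $\err_k(f'';\mu'')\le2\epsilon$, then $\err_{k'}(f;\mu)\le4\epsilon$ for some $k'=O(kW/\delta)$.
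\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
The function $f''$ is a minor of $f$, so it is $(r,\epsilon)$-concentrated. Apply Theorem~\ref{thm:width} to $f''$ and $\mu''$ (if $U=V$, then $f''$ is constant), and then apply Lemma~\ref{lem:reduce}. Since $W=O(L^2/\delta)$ and $1/\tau=O(\delta^{-2})$, we have $1/\gamma=(L/\delta)^{O(\delta^{-2})}$. The resulting degree is $r\,(L/\delta)^{O(\delta^{-2})}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ac0}]
Taking a minor increases neither size nor depth. By Lemma~\ref{lem:tal}, $f$ is $(r,\epsilon/4)$-concentrated with $r=O_d(\log^{d-1}(2s)\log(1/\epsilon))$. Now use Theorem~\ref{thm:transfer} and Lemma~\ref{lem:kkms}.
\end{proof}

Section~\ref{sec:criterion} states the decay estimate behind Theorem~\ref{thm:width}, and Appendix~\ref{app:width} completes the proof of that theorem. Lemma~\ref{lem:reduce} is proved in Section~\ref{sec:reduce}, and Corollary~\ref{cor:fool} in Appendix~\ref{app:fool}.

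\section{A variance criterion for the decay of high-degree functions}\label{sec:criterion}

We return to the general setting of Section~\ref{sec:field}. For a function $g$, define
\[
\Phi_g(t):=\E\big[\E[g(\sigma)\mid Y_t]^2\big].
\]
This equals $\langle g,P_tg\rangle_\mu$, where $P_t$ is the field dynamics. The following condition is the usual spectral independence hypothesis for bounding the spectral gap of $P_t$.

\begin{condition}\label{cond}
Let $T>0$, and let $\eta:[0,T]\to[0,\infty)$ be bounded and piecewise continuous. For all $t\in(0,T]$, $A\subseteq\B$ and $a\in\R^\B$,
\[
\Var_{\nu_{t,A}}\Big(\sum_e\rho_ea_e\phi_e\Big)\le\eta(t)\sum_e\rho_e\,\nu_{t,A}(\phi_e)\,a_e^2.
\]
\end{condition}

On functions orthogonal to low-degree polynomials, the same hypothesis gives decay that is exponential in the degree.

\begin{theorem}\label{thm:decay}
Assume Condition~\ref{cond}, and let $I=\int_0^T\eta(t)\,\dd t$. Suppose that each $\phi_e$ has degree at most $D$. Let $\ell\ge1$ be an integer, and let $g$ be orthogonal in $L^2(\mu)$ to all polynomials of degree at most $D(\ell-1)$. Then
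\[
\forall t\in(0,T],\qquad\Phi_g(t)\le(t/T)^{\ell\exp(-2I)}\,\|g\|_\mu^2.
\]
\end{theorem}

\begin{remark}[scope of the criterion]
Theorem~\ref{thm:decay} does not assume that $\mu$ is an Ising model. It only involves conditioning on events $\phi_e=1$, and asks nothing about pinning spins to arbitrary values. This is why it can hold when the Glauber dynamics is slow.
\end{remark}

\begin{theorem}\label{thm:verify}
The bond channel of Section~\ref{sec:main} satisfies Condition~\ref{cond} with $T=1+\theta$ and
\[
\eta(t)=\begin{cases}\dfrac2{\tau(1-t)}&\text{if }t<1-\theta,\\[2mm] 4/\theta&\text{if }|1-t|\le\theta.\end{cases}
\]
Consequently, $\Phi_g(1)\le\e^{-\gamma\ell}\|g\|_\mu^2$ whenever $g$ is orthogonal to all polynomials of degree at most $2\ell$.
\end{theorem}

These two theorems are proved in Appendices~\ref{app:decay} and~\ref{app:verify}.

\section{Unbounded width via capping and freezing}\label{sec:reduce}

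We would like to condition on all heavily coupled vertices having spin $+1$. This event is likely, but an approximating polynomial can be enormous on its complement. We suppress it there with the following factor.

\begin{lemma}\label{lem:gate}
For $a\in(0,1)$ and an integer $m\ge0$, there is a polynomial $q$ of degree at most $m$ with $q(0)=1$ and $|q(j)|\le a^{m-j}/(1-a)$ for all integers $j\ge1$.
\end{lemma}
\begin{proof}
Define $q(j)$ by
\[
\sum_{j\ge0}q(j)z^j=1+\frac{z(a^2-z)^m}{(1-z)^{m+1}}.
\]
Over the common denominator $(1-z)^{m+1}$, the terms of degree $m+1$ in the numerator cancel. Hence $q(j)$ agrees with a polynomial of degree at most $m$ for all $j\ge0$. Clearly $q(0)=1$. On the circle $|z|=a$ we have $|a^2-z|=a|1-z|$, so the fraction has modulus at most $a^m/(1-a)$ there. Cauchy's estimate gives the bound on $q(j)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
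Note that $L\ge2$ and $\e^{-2L}=\epsilon^2/(4n^2)$.

\paragraph{Capping.}
Let $J'=\min(J,L)$ and $h'=\min(h,L)$ coordinatewise, and let $\mu'=\mu_{J',h'}$. Then $\mu=w\mu'/\mu'(w)$, where
\[
w(\sigma)=\exp\Big(-\sum_{e\in E}(J_e-J'_e)(1-\sigma_e)-\sum_v(h_v-h'_v)(1-\sigma_v)\Big)\le1.
\]
We have $w=1$ when all capped bonds are satisfied. By Lemma~\ref{lem:gks}, a capped bond has $\mu'(\sigma_e)\ge\tanh L$, so it is unsatisfied with probability at most $\e^{-2L}$. There are at most $n^2$ bonds. Thus $\mu'(w)\ge1/2$, and
\begin{equation}\label{eq:dom}
\mu\le2\mu'\quad\text{pointwise}.
\end{equation}

\paragraph{Freezing.}
Define
\[
U=\Big\{v:\tanh(\delta/2)\sum_u\tanh J'_{uv}\ge L\Big\},\qquad X(\sigma)=\sum_{v\in U}\frac{1-\sigma_v}2.
\]
Take $v\in U$ and any model with couplings $J'$ and fields at least $\delta/2$. By Lemma~\ref{lem:gks}, $\E\sigma_v$ can only decrease if we keep just the star at $v$, with field $\delta/2$ on its leaves and $0$ at $v$. Summing out the leaves gives
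\[
\E\sigma_v\ge\tanh\Big(\sum_u\artanh\big(\tanh(\delta/2)\tanh J'_{uv}\big)\Big)\ge\tanh L.
\]
So $\Pr[X\ge1]\le n\e^{-2L}\le\epsilon^2/4$ in every such model. This applies to $\mu'$. It also applies to $\tilde\mu\propto\e^{\delta X}\mu'$, which is $\mu'$ with the fields on $U$ lowered by $\delta/2$. Since $\tilde\mu(X=0)=\mu'(X=0)/\mu'(\e^{\delta X})$, we get
\begin{equation}\label{eq:tail}
\mu'(X\ge1)\le\epsilon^2/4,\qquad\mu'(\e^{\delta X})\le2.
\end{equation}

Let $\mu''$ be the law of $\sigma_{V\setminus U}$ under $\mu'$ given $X=0$. It is ferromagnetic, with fields at least $\delta$. Since $x\le2L\tanh x$ on $[0,L]$, every $v\notin U$ has $\sum_{u\in V}J'_{uv}\le W$. Hence $\mu''$ has width at most $W$, and flipping one spin changes the probability of a configuration by a factor of at most $\e^{2(W+L)}\le\e^{4W}$.

\paragraph{The polynomial.}
Let $p$ be the orthogonal projection of $f''$ onto degree at most $k$ in $L^2(\mu'')$. Then $\|p\|_{\mu''}\le1$. For any points $x,\sigma$ of the cube, Taylor's formula gives
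\[
|p(x)|\le\sum_{|S|\le k}2^{|S|}|\partial_Sp(\sigma)|\le\sum_{|S|\le k}\ \sum_{S'\subseteq S}|p(\sigma^{S'})|,
\]
where $\sigma^{S'}$ is $\sigma$ flipped on $S'$. Averaging over $\sigma\sim\mu''$ yields
\[
\|p\|_\infty\le\sum_{|S|\le k}(2\e^{4W})^{|S|}\le(3n\e^{4W})^k=:M.
\]
Take $q$ from Lemma~\ref{lem:gate} with $a=\e^{-\delta/2}$ and $m=\lceil\frac2\delta\log\frac{9M}{\delta\epsilon}\rceil$, and note that $1-a\ge\delta/3$. The polynomial $P=p\cdot q(X)$ has degree at most $k+m=O(kW/\delta)$. Splitting according to whether $X=0$, and using~\eqref{eq:tail},
\[
\|f-P\|_{\mu'}^2\le4\epsilon^2+2\mu'(X\ge1)+2M^2\cdot\frac{9\,\e^{-\delta m}}{\delta^2}\,\mu'(\e^{\delta X})\le5\epsilon^2.
\]
By~\eqref{eq:dom}, $\|f-P\|_\mu^2\le10\epsilon^2\le(4\epsilon)^2$.
\end{proof}

\appendix

\section{Decay along a Poisson channel (Proof of Theorem~\ref{thm:decay})}\label{app:decay}

Write $\Phi=\Phi_g$. For a function $F$ of a count vector $N\in\mathbb Z_{\ge0}^\B$, let $\nabla_eF(N)=F(N+\mathbf 1_e)-F(N)$. With $\nu=\nu_{t,\mathrm{supp}N}$, define the following functions of $(t,N)$:
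\[
\Gamma=\nu(g),\quad m_e=\nu(\phi_e),\quad m_{ee'}=\nu(\phi_e\phi_{e'}),\quad\Gamma_e=\nabla_e\Gamma,\quad\Gamma_{ee'}=\nabla_e\nabla_{e'}\Gamma.
\]
They are smooth in $t$ and depend on $N$ only through its support. Also $m_e>0$, by the assumption in Section~\ref{sec:field}. Inside expectations they are evaluated at $N=N(t)$, so $\Phi=\E\Gamma^2$.

\begin{lemma}\label{lem:deriv}
For $t>0$ we have $\Phi'=\E\sum_e\rho_em_e\Gamma_e^2$ and $\Phi''=Q-2\Xi$, where
\[
Q=\E\sum_{e,e'}\rho_e\rho_{e'}m_{ee'}\Gamma_{ee'}^2,\qquad
\Xi=\E\sum_{e,e'}\rho_e\rho_{e'}(m_{ee'}-m_em_{e'})\Gamma_e\Gamma_{e'}.
\]
\end{lemma}
\begin{proof}
Adding $\mathbf 1_e$ to $N$ conditions $\nu$ on $\phi_e=1$. Hence $m_e\Gamma_e=\Cov_\nu(g,\phi_e)$, and
\begin{equation}\label{eq:dt}
\partial_t\Gamma=-\Cov_\nu(g,H)=-\sum_{e'}\rho_{e'}m_{e'}\Gamma_{e'}.
\end{equation}
Given $\sigma$, the process $Y_t$ is a finite Markov chain. So for any $\psi(\sigma)$ and any smooth function $F$ of $t$ and $\mathrm{supp}\,N$,
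\begin{equation}\label{eq:forward}
\frac{\dd}{\dd t}\E[\psi F]=\E\Big[\psi\,\partial_tF+\psi\sum_{e'}\rho_{e'}\phi_{e'}\nabla_{e'}F\Big].
\end{equation}
By conditioning on $N(t)$, we may replace $\phi_e$ by $m_e$, and $\phi_e\phi_{e'}$ by $m_{ee'}$, in such expectations.

Take $\psi=1$ and $F=\Gamma^2$, so that $\nabla_{e'}F=2\Gamma\Gamma_{e'}+\Gamma_{e'}^2$. The terms containing $\Gamma$ cancel by~\eqref{eq:dt}. This gives the formula for $\Phi'$, which also equals $\sum_e\rho_e\E[\phi_e\Gamma_e^2]$.

Next apply $\nabla_e$ to~\eqref{eq:dt}. Since $m_{e'}(N+\mathbf 1_e)=m_{ee'}/m_e$,
\[
m_e\,\partial_t\Gamma_e=-\sum_{e'}\rho_{e'}\big(m_{ee'}(\Gamma_{e'}+\Gamma_{ee'})-m_em_{e'}\Gamma_{e'}\big).
\]
Now use~\eqref{eq:forward} with $\psi=\phi_e$ and $F=\Gamma_e^2$:
\begin{align*}
\frac{\dd}{\dd t}\E[\phi_e\Gamma_e^2]
&=\E\Big[2\Gamma_e\,m_e\,\partial_t\Gamma_e+\sum_{e'}\rho_{e'}m_{ee'}(2\Gamma_e\Gamma_{ee'}+\Gamma_{ee'}^2)\Big]\\
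&=\E\sum_{e'}\rho_{e'}\big(m_{ee'}\Gamma_{ee'}^2-2(m_{ee'}-m_em_{e'})\Gamma_e\Gamma_{e'}\big).
\end{align*}
Multiply by $\rho_e$ and sum over $e$.
\end{proof}

\begin{lemma}\label{lem:cs}
For $t>0$ we have $(\Phi')^2\le\Phi\cdot(\Phi'/t+Q)$.
\end{lemma}
\begin{proof}
Fix $t$ and condition on $\sigma$; write $\E_\sigma$ for the conditional expectation. The counts are then independent Poisson variables with means $\lambda_e=t\rho_e\phi_e(\sigma)$. Define
\[
\mathcal LF(N)=\sum_e\big(N_e\,\nabla_eF(N-\mathbf 1_e)-\lambda_e\nabla_eF(N)\big).
\]
For functions of at most polynomial growth,
\[
\E_\sigma[F_1\,\mathcal LF_2]=\sum_e\lambda_e\E_\sigma[\nabla_eF_1\,\nabla_eF_2],
\qquad\nabla_e\mathcal L=\mathcal L\nabla_e+\nabla_e.
\]
The first identity follows from $\E_\sigma[N_eF(N)]=\lambda_e\E_\sigma F(N+\mathbf 1_e)$, and the second by expanding both sides. Using the first, then the second, then the first again, we find
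\[
\E_\sigma(\mathcal L\Gamma)^2=\sum_e\lambda_e\E_\sigma[\Gamma_e(\Gamma_e+\mathcal L\Gamma_e)]
=\sum_e\lambda_e\E_\sigma\Gamma_e^2+\sum_{e,e'}\lambda_e\lambda_{e'}\E_\sigma\Gamma_{ee'}^2.
\]
Averaging over $\sigma$ gives $\E(\mathcal L\Gamma)^2=t\Phi'+t^2Q$. Similarly $\E[\Gamma\,\mathcal L\Gamma]=t\Phi'$. The claim is the Cauchy--Schwarz inequality for $\Gamma$ and $\mathcal L\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
By~\eqref{eq:channel},
\[
\Phi(t)=\sum_{A\subseteq\B}\frac{\mu(g\,\phi_A\e^{-tH})^2}{\mu(\phi_A\e^{-tH})}\prod_{e\in A}(\e^{t\rho_e}-1).
\]
The denominators are positive, so $\Phi$ is real analytic on $\R$. Orthogonality gives $\mu(g\,\phi_AH^j)=0$ whenever $|A|+j<\ell$. Hence the summand of $A$ vanishes at $t=0$ to order at least $|A|+2\max(\ell-|A|,0)\ge\ell$.

We may assume that $\Phi$ is not identically zero. It is analytic and nondecreasing on $[0,T]$, so it is positive on $(0,T]$. The function $R(t)=t\Phi'(t)/\Phi(t)$ then satisfies $\lim_{t\downarrow0}R(t)\ge\ell$.

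Condition~\ref{cond}, applied to each posterior with $a_e=\Gamma_e$, gives $\Xi\le\eta\Phi'$. By Lemmas~\ref{lem:deriv} and~\ref{lem:cs},
\[
R'=\frac t\Phi\Big(\frac{\Phi'}t+Q-2\Xi-\frac{(\Phi')^2}\Phi\Big)\ge-\frac{2t\,\Xi}\Phi\ge-2\eta R.
\]
Thus $R\ge\ell\e^{-2I}$ on $(0,T]$. Integrate $(\log\Phi)'=R/t$ from $t$ to $T$, and use $\Phi(T)\le\|g\|_\mu^2$.
\end{proof}

\section{Variance of ferromagnetic bonds (Proof of Theorem~\ref{thm:verify})}\label{app:verify}

We first prove a variance bound that is uniform in the couplings. Consider a finite loopless multigraph with a ghost vertex of spin $+1$, and the distribution proportional to $\exp(\sum_eK_e\sigma_e)$, where all $K_e>0$. Suppose each non-ghost vertex has one designated \emph{reserve} edge to the ghost, with coupling at least $\delta/2$. All other edges are called \emph{ordinary}.

\begin{lemma}\label{lem:current}
If the real numbers $b_e$ vanish on reserve edges, then
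\[
\Var\Big(\sum_eK_eb_e\sigma_e\Big)\le\frac2\tau\sum_eK_eb_e^2.
\]
\end{lemma}
\begin{proof}
Call a vector $j$ of nonnegative integer edge multiplicities \emph{even} if every vertex has even degree. It is enough to check the non-ghost vertices. Expanding the exponentials and summing over the spins shows that the partition function is a constant multiple of $\sum_{j\text{ even}}\prod_eK_e^{j_e}/j_e!$. Let $j$ be a random even vector with these weights. Replace $K_e$ by $K_e(1+xb_e)$ and differentiate the logarithm of the partition function twice at $x=0$. This gives
\[
\Var\Big(\sum_eK_eb_e\sigma_e\Big)=\Var\Big(\sum_eb_ej_e\Big)-\sum_eb_e^2\,\E j_e.
\]
Differentiating once in $K_e$ gives $\E j_e=K_e\E\sigma_e\le K_e$. It therefore suffices to show, for an independent copy $j'$ of $j$ and $M=j+j'$, that
\begin{equation}\label{eq:two}
\E\Big(\sum_eb_e(j_e-j'_e)\Big)^2\le\frac2\tau\sum_eb_e^2\,\E M_e.
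\end{equation}

View $M$ as a multigraph with $M_e$ labelled copies of each edge $e$. Given $M$, an even $j$ has probability proportional to $\prod_e\binom{M_e}{j_e}$. So $j$ is distributed as the multiplicity vector of a uniformly random even subgraph $S$ of $M$. Put $s_c=1$ if the copy $c$ lies in $S$, and $s_c=-1$ otherwise. Then $\sum_eb_e(j_e-j_e')=\sum_cb_cs_c$, where $b_c=b_e$ for a copy $c$ of $e$.

Call two copies \emph{equivalent} if every even subgraph of $M$ contains both or neither. Even subgraphs form a vector space over $\mathbb F_2$. Hence $\E[s_cs_{c'}\mid M]$ is $1$ for equivalent copies and $0$ otherwise. Let $z(c)$ be the number of ordinary copies equivalent to $c$. The Cauchy--Schwarz inequality within each class gives
\begin{equation}\label{eq:class}
\E\Big[\Big(\sum_cb_cs_c\Big)^2\,\Big|\,M\Big]\le\sum_{c\text{ ordinary}}b_c^2\,z(c).
\end{equation}

To bound $z(c)$, condition on the values of $j,j'$ on ordinary edges and on their parities on reserve edges. Denote this information by $\mathcal F$. Call a vertex \emph{anchored} if it is the ghost or its reserve edge has $M_e>0$. Given $\mathcal F$, the reserve multiplicities are independent. Each $M_e$ among them vanishes with probability either $0$ or $\cosh^{-2}K_e\le1-\tau$. So vertices are anchored independently, each with probability at least $\tau$.

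Let $M^0$ consist of all ordinary copies and the first copy of each reserve edge with $M_e$ odd. This is an even subgraph of $M$, and it is determined by $\mathcal F$. Fix an ordinary copy $c$. Using only $\mathcal F$, choose a cycle of $M^0$ through $c$, with distinct vertices $v_1,\dots,v_l$, where $l\ge2$ and $c$ joins $v_l$ to $v_1$. Let $\alpha$ be the length of the initial run of unanchored vertices in $v_1,\dots,v_l$, and let $\alpha'$ be the same for $v_l,\dots,v_1$. We claim that
\[
z(c)\le1+\alpha+\alpha'.
\]
Every copy equivalent to $c$ lies in every cycle of $M$ through $c$. If at most one $v_i$ is anchored, the chosen cycle has length $l\le1+\alpha+\alpha'$, which proves the claim. Otherwise, take the arc through $c$ between the nearest anchored vertices on its two sides. Its endpoints are distinct and it has $1+\alpha+\alpha'$ edges. They are all ordinary, because a reserve copy has both endpoints anchored. Adding a reserve copy at each non-ghost endpoint closes the arc into a cycle of $M$, which proves the claim in this case too.

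Thus $\E[z(c)\mid\mathcal F]\le1+2(1-\tau)/\tau\le2/\tau$. Taking expectations in~\eqref{eq:class} proves~\eqref{eq:two}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:verify}]
Fix $t$, $A$ and $a$. Put $\nu=\nu_{t,A}$ and $F=\sum_e\rho_ea_e\phi_e$. Contract the bonds of $A$, where contracting a vertex bond merges that vertex with the ghost. We call the resulting non-ghost vertices \emph{free clusters}. By~\eqref{eq:post}, $\nu$ is an Ising model on the free clusters. Bonds that become loops contribute constants to $F$ and can be dropped.

\paragraph{The ferromagnetic range $t<1-\theta$.}
Give each free cluster $C$ a reserve edge of coupling $\delta|C|/2$. The remaining couplings are
\[
K_{uv}=(1-t)J_{uv},\qquad K_v=h_v-t\delta/4-\delta/2\ge\delta/4.
\]
In both cases $K_e\ge(1-t)\rho_e/2$. Lemma~\ref{lem:current} with $b_e=\rho_ea_e/(2K_e)$ gives
\[
\Var_\nu F\le\frac1{\tau(1-t)}\sum_e\rho_ea_e^2.
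\]
By Lemma~\ref{lem:gks}, $\nu(\phi_e)\ge1/2$ for every bond. This proves the condition with $\eta(t)=2/(\tau(1-t))$.

\paragraph{The Dobrushin window $|1-t|\le\theta$.}
Here $t\le9/8$. Whatever the other spins are, the local field at a free cluster $C$ is at least
\[
|C|\,(\delta-t\delta/4-\theta W)\ge\delta|C|/2.
\]
So $C$ has spin $-1$ with conditional probability at most $\min(\frac12,\e^{-\delta|C|})$. In particular, $\nu(\phi_e)\ge1/4$ for every bond.

Let $J(C,C')$ be the sum of $J_{uv}$ over edges between $C$ and $C'$. Flipping $C'$ moves the local field at $C$ by at most $2\theta J(C,C')$. Therefore
\[
\sum_{C'\ne C}c_{CC'}\le\frac{\theta W|C|}{\cosh^2(\delta|C|/2)}\le\frac12\,\delta|C|\,\e^{-\delta|C|}\le\frac12,
\]
and Lemma~\ref{lem:dob} applies. Write $e\sim C$ if the bond $e$ meets $C$. Since $\sum_{e\sim C}\rho_e\le3W|C|$,
\[
\Var_\nu(F\mid\sigma_{-C})\le\e^{-\delta|C|}\Big(\sum_{e\sim C}\rho_e|a_e|\Big)^2
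\le3W|C|\,\e^{-\delta|C|}\sum_{e\sim C}\rho_ea_e^2\le\frac{2W}\delta\sum_{e\sim C}\rho_ea_e^2.
\]
Each bond meets at most two clusters, so $\Var_\nu F\le(8W/\delta)\sum_e\rho_ea_e^2$. This proves the condition with $\eta(t)=4/\theta$.

\paragraph{Decay at time $1$.}
We have $I=(2/\tau)\log(1/\theta)+8$, so $\e^{-2I}=\e^{-16}\theta^{4/\tau}$. Also $\log T\ge\theta/2$. Theorem~\ref{thm:decay} with $D=2$ and $t=1$ gives $\Phi_g(1)\le\e^{-\gamma\ell}\|g\|_\mu^2$.
\end{proof}

\section{Analysis of the estimator (Proof of Theorem~\ref{thm:width})}\label{app:width}

We use three properties of Algorithm~\ref{alg:est}.

First, given $B$, the representative spins follow $\pi_B$ and $f(\sigma)=f_B(\sigma)$. The minor $f_B$ is $(r,\epsilon)$-concentrated, so Lemma~\ref{lem:product} gives
\begin{equation}\label{eq:e1}
\E\big(f(\sigma)-p_B(\sigma)\big)^2\le2\epsilon^2.
\end{equation}
Second, given $\sigma$ and $B$, the vertices $v$ enter $Y_1$ independently with probabilities $(1-\e^{-\delta/2})\phi_v(\sigma)$. Hence
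\begin{equation}\label{eq:e2}
\E[\Psi\mid\sigma,B]=p_B(\sigma).
\end{equation}
Third, $|f_B^{=S}|\le2^{|S|}$. By M\"obius inversion, a function from $\{0,1\}^S$ to $[-1,1]$ has monomial coefficients of total absolute value at most $3^{|S|}$. So $\sum_S|c_S|\le\sum_{i\le2r}\binom ni6^i\le(7n)^{2r}$. Since $1-\e^{-\delta/2}\ge\delta/3$,
\begin{equation}\label{eq:e3}
|\Psi|\le(21n/\delta)^{2r}.
\end{equation}

Let $g$ be $f$ minus its orthogonal projection, in $L^2(\mu)$, onto polynomials of degree at most $2\ell$. By~\eqref{eq:e2},
\[
\|g\|_\mu^2=\E[gf]=\E[g\,(f-p_B)]+\E\big[\Psi\cdot\E[g\mid Y_1]\big].
\]
Bound the first term using~\eqref{eq:e1}, and the second using~\eqref{eq:e3} and Theorem~\ref{thm:verify}. This gives
\[
\|g\|_\mu^2\le\Big(\sqrt2\,\epsilon+(21n/\delta)^{2r}\e^{-\gamma\ell/2}\Big)\|g\|_\mu\le\big(\sqrt2+\tfrac12\big)\epsilon\,\|g\|_\mu,
\]
by the choice of $\ell$. Hence $\err_{2\ell}(f;\mu)=\|g\|_\mu\le2\epsilon$.\qed

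\section{Matching local marginals (Proof of Corollary~\ref{cor:fool})}\label{app:fool}

We follow Braverman~\cite{Bra10}, with Theorem~\ref{thm:ac0} in place of the theorem of~\cite{LMN93}. His main lemma holds for every distribution.

\begin{lemma}[\cite{Bra10}]
Let $F$ be a $\{0,1\}$-valued circuit of depth $d$ and size $s$, let $\pi$ be a distribution on its inputs, and let $\xi\in(0,1/4]$. There are a polynomial $P$ and a $\{0,1\}$-valued circuit $Z$ of depth at most $d+3$ such that $\pi(Z=1)\le\xi$, and $P=F$ wherever $Z=0$. Moreover, $\deg P$, $\log\|P\|_\infty$, and the logarithm of the size of $Z$ are all at most $(\log(2s/\xi))^{O(d)}$.
\end{lemma}

Apply the lemma with $F=(1+f)/2$, $\pi=(\mu+\nu)/2$ and $\xi=\epsilon/16$. Then $\mu(Z),\nu(Z)\le2\xi$. Theorem~\ref{thm:ac0} gives a polynomial $\tilde Z$ of degree $(\log(2ns/\epsilon))^{O_{\delta,d}(1)}$ with $\|P\|_\infty\|Z-\tilde Z\|_\mu\le\sqrt\xi$.

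Put $F'=\max(F,Z)$ and $P'=P(1-\tilde Z)$. Since $F'-P(1-Z)=Z$, we have $\|F'-P'\|_\mu^2\le(\sqrt2+1)^2\xi\le6\xi$. Also $P'=0$ wherever $F'=0$, so
\[
1-(1-P')^2=F'-(F'-P')^2\le F'.
\]
For $k\ge2\deg P'$, the polynomial on the left has the same mean under $\mu$ and $\nu$. The bound on $\deg P'$ does not depend on $\nu$. Therefore
\[
\nu(F)\ge\nu(F')-2\xi\ge\mu(F')-8\xi\ge\mu(F)-\epsilon/2.
\]
The same argument for $1-F$ gives $|\nu(F)-\mu(F)|\le\epsilon/2$, that is, $|\E_\nu f-\E_\mu f|\le\epsilon$.\qed

\end{document}
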